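\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\DeclareMathOperator{\ex}{ex}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{conjecture}{Conjecture}

\title{Paths in $C_{2k}$-free graphs and a Moore bound for even cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gy\H{o}ri, Salia, Tompkins and Zamora counted paths in graphs with no long path. We count short paths when only the cycle $C_{2k}$ is forbidden. Apart from a lower-order number of exceptional paths, two vertices are joined by at most $(k-1)^{\floor{\ell/2}}$ paths of length $\ell\le k$, and this is best possible for all $k$ and $\ell$. We deduce that
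\[
\ex(n,C_{2k})\le \tfrac12\sqrt{k-1}\,n^{1+1/k}+O_k(n),
\]
improving the bounds of Pikhurko, of Bukh and Jiang, and of He. The bipartite form of our bound is asymptotically attained for $C_{10}$ and $C_{14}$. For example, the largest $C_{10}$-free bipartite graph with parts of sizes $n$ and $4n$ has $(4+o(1))n^{6/5}$ edges. If $C_4$ is forbidden as well, the coefficient is at most $1/\sqrt2$ for every $k$.
\end{abstract}

\section{Introduction}

We write $P_\ell$ and $C_\ell$ for the path and the cycle with $\ell$ edges. The neighborhood and the degree of a vertex $v$ are $N(v)$ and $d(v)$, and $\N(H,G)$ is the number of copies of $H$ in $G$. As in \citet{AS}, $\ex(n,H,F)$ is the largest value of $\N(H,G)$ over $F$-free graphs $G$ on $n$ vertices, and $\ex(n,F)=\ex(n,P_1,F)$. The largest number of edges in an $F$-free bipartite graph with parts of sizes $m$ and $n$ is denoted by $z(m,n,F)$. Constants hidden in $O_k(\cdot)$ and $\Omega_k(\cdot)$ depend only on $k$.

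Our starting point is a classical bound for graphs with no long path, together with its counting version.

\begin{theorem}[\citealp{EG}]
For all $n$ and $k$, $\ex(n,P_k)\le (k-1)n/2$.
\end{theorem}

\begin{theorem}[\citealp{GSTZ}]\label{thm:gstz}
Fix $\ell$, and let first $n$ and then $k$ tend to infinity. Then
\[
\ex(n,P_{2\ell},P_k)=(1+o(1))\frac{k^\ell n^{\ell+1}}{2^{\ell+1}}.
\]
\end{theorem}

The lower bound comes from a clique joined to a large independent set. If the clique has $k-1$ vertices, then this graph contains neither $P_{2k-1}$ nor $C_{2k}$, and there are about $k-1$ choices for every second vertex of a short path. Exact results for even paths and even cycles in graphs of bounded circumference were obtained by \citet{ZW}. The counting problem with a single forbidden cycle was studied by \citet{GS} and \citet{GGMV}. Recently \citet{LW} and \citet{HC} determined the maximum number of shorter even cycles in a $C_{2k}$-free graph, asymptotically and exactly, respectively. See \citet{GP} for a survey.

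In these results the count is dominated by a few vertices of linear degree. They give no information on graphs in which all degrees are about $n^{1/k}$. This is the range that matters for the oldest question on $C_{2k}$-free graphs, namely how many edges they can have.

\begin{theorem}[\citealp{BS}]
For every $k\ge2$, $\ex(n,C_{2k})\le 100k\,n^{1+1/k}$.
\end{theorem}

The coefficient of $n^{1+1/k}$ was lowered to $8(k-1)$ by \citet{V}, to $k-1$ by \citet{P}, and to $80\sqrt{k}\log k$ by \citet{BJ}. For large $k$, the best bound we know of is the following.

\begin{theorem}[\citealp{He}]
For fixed $k$, $\ex(n,C_{2k})\le\bigl(16\sqrt{5k\log k}+o(1)\bigr)n^{1+1/k}$.
\end{theorem}

For bipartite graphs and odd $k$, \citet{NV} proved that
\[
z(m,n,C_{2k})\le(2k-3)\bigl((mn)^{\frac{k+1}{2k}}+m+n\bigr).
\]
The correct coefficient is known for the hexagon.

\begin{theorem}[\citealp{FNV}]\label{thm:fnv}
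We have $z(m,n,C_6)\le 2^{1/3}(mn)^{2/3}+O(m+n)$, and this is asymptotically attained when $n=2m$.
\end{theorem}

The problem is easier if all of $C_4,C_6,\dots,C_{2k}$ are forbidden. Then two vertices are joined by essentially one path of length $k$, and counting these paths gives the Moore bound $\frac12n^{1+1/k}+O_k(n)$; see \citet{LV}, and \citet{Hoory} for bipartite graphs. When only $C_{2k}$ is forbidden, many paths may share their ends. The following construction of \citet{LUW} shows this.

\begin{definition}
Let $H$ be a bipartite graph with parts $X$ and $Y$. We denote by $H^{(k)}$ the graph obtained by replacing every $y\in Y$ with $k-1$ copies, each adjacent to all vertices of $N(y)$.
\end{definition}

If $H$ has girth greater than $2k$, then $H^{(k)}$ is $C_{2k}$-free. A path in $H^{(k)}$ has $k-1$ choices for every second vertex, as in the construction for Theorem~\ref{thm:gstz}.

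We prove that no $C_{2k}$-free graph has substantially more freedom than this. As a result, the coefficient in the even cycle theorem is at most $\frac12\sqrt{k-1}$, and Theorem~\ref{thm:fnv} extends to every odd $k$. The extension is asymptotically attained for $k=5$ and $k=7$. For no odd $k$ can its coefficient be lowered without improving the Moore bound for bipartite graphs of girth greater than $2k$.

The proof draws on three earlier ideas. Discarding, one length at a time, the paths whose ends are joined too often goes back to \citet{FS}. The gain from looking at three consecutive levels, instead of two, was found by \citet{BJ}. We also use a weak form of the delta-system lemma of \citet{F}. The new step is to use this lemma to reduce the problem to finding a closed walk in a graph of bounded size, where it can be solved without loss.

In Section~\ref{sec:asy} we state our bounds and derive them from a single proposition on walks. Section~\ref{sec:walks} proves the proposition for $C_{2k}$-free graphs, and Section~\ref{sec:c4} proves its stronger form for graphs that also have no $C_4$. Section~\ref{sec:sharp} contains the sharp results for $C_{10}$ and $C_{14}$, and a conjecture.

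\section{Asymptotic Results}\label{sec:asy}

\begin{theorem}\label{thm:paths}
Let $2\le\ell\le k$, and let $G$ be a $C_{2k}$-free graph with $n$ vertices and maximum degree $\Delta$. One can discard $O_k(n\Delta^{\ell-1})$ copies of $P_\ell$ so that any two vertices are the ends of at most $(k-1)^{\floor{\ell/2}}$ of the remaining copies. In particular,
\[
\N(P_\ell,G)\le (k-1)^{\floor{\ell/2}}\binom n2+O_k(n\Delta^{\ell-1}).
\]
\end{theorem}

\begin{theorem}\label{thm:main}
For every $k\ge2$,
\[
\ex(n,C_{2k})\le \tfrac12(k-1)^{\floor{k/2}/k}\,n^{1+1/k}+O_k(n).
\]
\end{theorem}

\begin{theorem}\label{thm:bip}
For every odd $k\ge3$ and all $m$ and $n$,
\[
z(m,n,C_{2k})\le (k-1)^{\frac{k-1}{2k}}(mn)^{\frac{k+1}{2k}}+O_k(m+n).
\]
\end{theorem}

\begin{theorem}\label{thm:c4}
For every $k\ge3$,
\[
\ex(n,\{C_4,C_{2k}\})\le \tfrac1{\sqrt2}\,n^{1+1/k}+O_k(n).
\]
\end{theorem}

Theorem~\ref{thm:main} is asymptotically sharp for $k=2$. For $k=3$ it is slightly weaker than the bound of \citet{FNV}. For every $k\ge4$ it improves the coefficients listed in the introduction. For $C_8$ and $C_{10}$, the coefficients $3$ and $4$ of \citet{P} become $0.867$ and $0.871$. The constants in our error terms grow very quickly with $k$, so the improvement is for fixed $k$ and large $n$.

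All our lower bounds come from the graphs $H^{(k)}$.

\begin{lemma}[\citealp{LUW}]\label{lem:blow}
If $H$ is bipartite and has girth greater than $2k$, then $H^{(k)}$ is $C_{2k}$-free.
\end{lemma}

\begin{proof}
A copy of $C_{2k}$ projects to a closed walk in $H$, whose edges form a tree by the girth assumption. The walk visits each vertex of $X$ at most once, so all vertices of $X$ in this tree are leaves. Hence the tree contains only one vertex $y\in Y$. The cycle then uses $k$ copies of $y$, but there are only $k-1$.
\end{proof}

To see that the multiplicity in Theorem~\ref{thm:paths} is best possible, let $H$ be regular of large degree and of girth greater than $2k$. Every path of length $\ell$ in $H$ that starts in $X$ has $\floor{\ell/2}$ inner vertices in $Y$. It therefore gives $(k-1)^{\floor{\ell/2}}$ paths with common ends in $H^{(k)}$. Thus $\Omega_k(n\Delta^\ell)$ pairs of vertices of $H^{(k)}$ are joined by this many paths.

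The four theorems follow from the next proposition. It allows the steps of a walk to be restricted to prescribed lists, which we will use to control the maximum degree.

\begin{proposition}\label{prop}
For every $k\ge2$ there is a constant $C=C(k)\ge1$ with the following property. Suppose that either
\begin{enumerate}
\item[(i)] $G$ is $C_{2k}$-free and $\tau=k-1$, or
\item[(ii)] $k\ge3$, $G$ is $\{C_4,C_{2k}\}$-free and $\tau=2$.
\end{enumerate}
Let $v$ be a vertex of $G$, let $1\le\ell\le k$, and let $D_0,\dots,D_{\ell-1}\ge1$ be real numbers with minimum $D$. For every vertex $x$ and every $0\le i<\ell$, fix a set $N_i(x)\subseteq N(x)$ of size at most $D_i$. Call a walk $v_0v_1\dots v_\ell$ \emph{listed} if $v_0=v$ and $v_{i+1}\in N_i(v_i)$ for all $i$.

Then one can discard at most $C D_0D_1\cdots D_{\ell-1}/D$ listed walks so that at most $\tau^{\floor{\ell/2}}$ of the others end at any one vertex.
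\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Order the vertices, and regard each path as a walk starting at its smaller end. Apply Proposition~\ref{prop} at every vertex, with $N_i(x)=N(x)$ and $D_i=\Delta$.
\end{proof}

For the other theorems we need the standard lower bounds on the number of walks. The first is due to \citet{BR}.

\begin{lemma}\label{lem:walks}
A graph with $n$ vertices and average degree $d$ has at least $nd^k$ walks of length $k$. If $k$ is odd, then a bipartite graph with $e$ edges and parts of sizes $m$ and $n$ has at least $e^k/(mn)^{(k-1)/2}$ walks of length $k$ starting in the first part.
\end{lemma}

\begin{proof}
Choose $v_0v_1$ uniformly among all oriented edges, or among those leaving the first part in the bipartite case. Choose each later $v_{i+1}$ uniformly in $N(v_i)$. Every $v_i$ is then distributed proportionally to the degrees, in the whole graph or in its part. By the convexity of $x\log x$, the expectation $\mathbb E\log d(v_i)$ is at least the logarithm of the corresponding average degree. The entropy of the walk is the entropy of $v_0v_1$ plus $\sum_{i=1}^{k-1}\mathbb E\log d(v_i)$, and it is at most the logarithm of the number of walks.
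\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:c4}]
Take $\tau$ as in Proposition~\ref{prop}, and put $\kappa=\tau^{\floor{k/2}}$ and $K=2^{k^2}C$. We show that every graph as in (i) or (ii) with $n$ vertices has at most $\frac12 n(\kappa n)^{1/k}+Kn$ edges. Let $G$ be a counterexample with $n$ minimal. Let $\delta$, $d$ and $\Delta$ be its minimum, average and maximum degree. Deleting a vertex of minimum degree shows that
\[
\delta\ge\tfrac12(\kappa n)^{1/k}+K.
\]

First apply Proposition~\ref{prop} with $\ell=k$ at a vertex $v$ of degree $\Delta$. Take $N_0(v)=N(v)$, and let all other lists have size exactly $\delta$. There are $\Delta\delta^{k-1}$ listed walks, and at most half of them are discarded, since $\delta\ge2C$. Hence $\Delta\delta^{k-1}\le2\kappa n\le2(2\delta)^k$, and so $\Delta\le2^{k+1}d$.

Now apply the proposition at every vertex, with $N_i(x)=N(x)$ and $D_i=\Delta$. By Lemma~\ref{lem:walks},
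\[
d^k\le\kappa n+C\Delta^{k-1}\le\kappa n+Kd^{k-1}.
\]
As $d>(\kappa n)^{1/k}$, dividing by $d^{k-1}$ gives $d\le(\kappa n)^{1/k}+K$. This contradicts the choice of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Put $\kappa=(k-1)^{(k-1)/2}$ and $K=2^{k^2}C$, and define $f=f(m,n)$ by $f^k=\kappa(mn)^{(k+1)/2}$. Suppose that $G$ is $C_{2k}$-free, has parts $X$ and $Y$ of sizes $m$ and $n$, and has $e>f+K(m+n)$ edges. Choose $G$ with $m+n$ minimal. By concavity, $f(m,n)-f(m-1,n)\ge f/(2m)$. So the minimum degrees in the two parts satisfy
\[
\delta_X\ge\frac f{2m}+K\qquad\text{and}\qquad\delta_Y\ge\frac f{2n}+K .
\]

Let $v\in X$. Apply Proposition~\ref{prop} with $\ell=k$, with $N_0(v)=N(v)$, and with later lists of sizes $\delta_Y$ and $\delta_X$ alternately. (Lists at vertices of the wrong part are empty.) All listed walks end in $Y$, and at most half are discarded. Hence
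\[
2\kappa n\ge d(v)(\delta_X\delta_Y)^{(k-1)/2}\ge d(v)\,\frac{2^{1-k}\kappa mn}{f}.
\]
Thus the degrees in $X$ are at most $2^kf/m\le2^ke/m$. By symmetry, the degrees in $Y$ are at most $2^ke/n$.

Now apply the proposition at every $v\in X$ with full neighborhoods, taking $D_i=2^ke/m$ for even $i$ and $D_i=2^ke/n$ for odd $i$. Then $D\ge e/(m+n)$, and Lemma~\ref{lem:walks} gives
\[
\frac{e^k}{(mn)^{(k-1)/2}}\le\kappa mn+\frac{K(m+n)e^{k-1}}{(mn)^{(k-1)/2}}.
\]
That is, $e^k\le f^k+K(m+n)e^{k-1}$. As $e>f$, we get $e\le f+K(m+n)$, a contradiction.
\end{proof}

\section{The number of walks from a vertex in $C_{2k}$-free graphs}\label{sec:walks}

In this section we prove Proposition~\ref{prop}. Sections~\ref{sec:discard} and~\ref{sec:lift} apply to both of its cases. Case (i) is completed in Section~\ref{sec:route}, and case (ii) in Section~\ref{sec:c4}. Note that $1\le\tau\le k-1$ in both cases. We write $\Pi_j=D_0D_1\cdots D_{j-1}$, with $\Pi_0=1$.

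A \emph{layered graph} has its \emph{nodes} divided into levels $0,1,2,\dots$, and every edge joins two consecutive levels. The lower end of an edge is a \emph{parent} of the upper end. A path is \emph{increasing} if each step goes up one level, and $y$ is an \emph{ancestor} of $x$ if there is an increasing path from $y$ to $x$.

\subsection{Discarding walks}\label{sec:discard}

We build a layered graph $\Gamma$ whose nodes on level $i$ are pairs $(x,i)$ with $x\in V(G)$. Level $0$ consists of the \emph{root} $(v,0)$. Level $1$ consists of the nodes $(x,1)$ with $x\in N_0(v)$, each joined to the root. We will ensure that every node other than the root has between $1$ and $\tau$ parents.

Let $2\le j\le\ell$, and suppose that the levels below $j$ have been built. For every node $(x,j-1)$ and every $y\in N_{j-1}(x)$, call the pair $(x,j-1)(y,j)$ a \emph{candidate edge}. Its \emph{weight} is the number of parents of $(x,j-1)$. As long as the remaining candidate edges at some $(y,j)$ have total weight greater than $\tau$, choose a minimal set of them with total weight greater than $\tau$, and delete it. We call such a set a \emph{bundle}. A bundle has at least $2$ and at most $\tau+1$ edges, and different bundles have no edge in common. The candidate edges that are left, and their upper ends, are added to $\Gamma$.

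Every node on level $j$ now has at most $\tau$ parents, and it is the last node of at most $\tau$ increasing paths of length two. By induction, it is reached from the root by at most $\tau^{\floor{j/2}}$ increasing paths.

We discard the listed walks that do not correspond to increasing paths in $\Gamma$. The first missing edge of such a walk lies in a bundle. A bundle on level $j$ accounts in this way for at most $k\cdot\tau^{k}\cdot D_j\cdots D_{\ell-1}$ walks. So Proposition~\ref{prop} is a consequence of the following claim.

\begin{claim}\label{cl:bundles}
The number of bundles on level $j$ is $O_k(\Pi_j/D)$.
\end{claim}

Given a bundle, form the layered graph consisting of its edges and of all increasing paths in $\Gamma$ from the root to their lower ends. The size of this graph is bounded in terms of $k$, so there are $O_k(1)$ possibilities for it up to a level-preserving isomorphism. It is enough to prove Claim~\ref{cl:bundles} for the bundles of one type $B$.

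Let $w$ be the only node of $B$ on level $j$. Let $S$ and $U$ be its levels $j-1$ and $j-2$, and put $m=|S|$. For $a\in U$, let $d_S(a)$ be the number of neighbors of $a$ in $S$. Every node of $B$ lies on an increasing path from the root to $w$, and by the definition of a bundle,
\begin{equation}\label{eq:weight}
m\ge2\qquad\text{and}\qquad\sum_{a\in U}d_S(a)\ge\tau+1 .
\end{equation}

For each bundle of type $B$, fix an isomorphism with $B$ and forget the second coordinates of the nodes. This gives a homomorphism $f\colon B\to G$ that is injective on each level. Let $\F$ be the family of these maps. A member $f$ of $\F$ is identified by the pair $(f(s),f(w))$, for any fixed $s\in S$, because bundles have no edge in common.

We say that $x$ \emph{determines} $y$ in a family of maps if $f(x)=g(x)$ implies $f(y)=g(y)$ for all members $f$ and $g$. This relation is reflexive and transitive, and it is inherited by subfamilies.

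\begin{claim}\label{cl:count}
If some node $x$ of $B$ determines a node $y$ on a higher level in a subfamily $\F'\subseteq\F$, then $|\F'|\le\Pi_j/D$.
\end{claim}

\begin{proof}
Let $x$ and $y$ be on levels $i<i'$. Suppose first that $y\ne w$. There are at most $\Pi_i$ possibilities for $f(x)$, and hence for $f(y)$. Given $f(y)$, there are at most $D_{i'}\cdots D_{j-1}$ possibilities for the image of a fixed increasing path from $y$ to $w$, and this image identifies $f$. The product of the two bounds is at most $\Pi_j/D$.

If $y=w$, fix an increasing path from the root through $x$ to some $s\in S$. There are at most $\Pi_{j-1}\le\Pi_j/D$ possibilities for its image. The image gives $f(s)$ and $f(x)$, hence also $f(w)$, and so it identifies $f$.
\end{proof}

\subsection{Lifting closed walks}\label{sec:lift}

The next lemma is a weak form of the delta-system lemma of \citet{F}. We include the short proof.

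\begin{lemma}\label{lem:hom}
For all positive integers $r$ and $b$ there is $c>0$ such that the following holds. Every finite family $\F$ of maps defined on a set $X$ of size at most $r$ has a subfamily $\F'$ with $|\F'|\ge c|\F|$ and with this property: for every $f\in\F'$, every $x\in X$ and every set $W$ of size at most $b$, there is $g\in\F'$ such that $g(x)=f(x)$, and $g(y)\notin W$ for all $y$ not determined by $x$ in $\F'$.
\end{lemma}

\begin{proof}
Put $\eta=1/(5r^2b)$. The \emph{$x$-classes} of a family are its maximal subfamilies with a constant value at $x$. A member is \emph{$(x,y)$-popular} if at least an $\eta$-fraction of its $x$-class agrees with it at $y$.

Start with $\h=\F$. Suppose that $x$ does not determine $y$ in $\h$, and that at least $|\h|/(2r^2)$ members are $(x,y)$-popular. In each $x$-class choose a most frequent value at $y$, and keep only the members with that value. At least $\eta|\h|/(2r^2)$ members are kept, and from now on $x$ determines $y$. So this process stops after at most $r^2$ rounds. Fix the resulting family $\h$.

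Remove every member that is $(x,y)$-popular in $\h$ for some pair such that $x$ does not determine $y$ in $\h$. This removes at most $|\h|/2$ members. Next, as long as some $x$-class of $\h$, for any $x$, retains a positive fraction of its members that is smaller than $1/(4r)$, remove the rest of that class. This removes at most $|\h|/4$ further members. Let $\F'$ be what is left.

Let $f\in\F'$, and let $M$ be the size of its $x$-class in $\h$. At least $M/(4r)$ members of this class are in $\F'$. If $x$ does not determine $y$ in $\F'$, then it does not determine $y$ in $\h$, so any given value at $y$ is taken by fewer than $\eta M$ of these members. Hence at most $rb\eta M=M/(5r)$ of them are unsuitable as $g$.
\end{proof}

Suppose that Claim~\ref{cl:bundles} fails, so that $|\F|$ exceeds $\Pi_j/D$ by a sufficiently large factor depending on $k$. If $x$ and $y$ are on different levels, then each determines the other among the maps with $f(x)=f(y)$. So by Claim~\ref{cl:count}, only $O_k(\Pi_j/D)$ members of $\F$ are not injective. Remove these, and apply Lemma~\ref{lem:hom} with $b=2k$. We obtain a family $\F'$ of more than $\Pi_j/D$ embeddings of $B$ into $G$. From now on, ``determines'' refers to $\F'$. We have two properties.
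\begin{enumerate}
\item[(D1)] No node determines a node on a higher level.
\item[(D2)] Every node other than $w$ determines all its ancestors.
\end{enumerate}
Property (D1) is Claim~\ref{cl:count}. For (D2), it is enough to consider a parent $y$ of a node $x\ne w$ on level $i$. Take $f\in\F'$, and let $W$ be the set of the at most $\tau$ vertices that give the parents of $(f(x),i)$ in $\Gamma$. Every $g\in\F'$ with $g(x)=f(x)$ has $g(y)\in W$. By Lemma~\ref{lem:hom}, $x$ determines $y$.

\begin{definition}
A closed walk $x_0x_1\dots x_L$ in $B$, with $x_L=x_0\ne w$, is \emph{admissible} if
\begin{enumerate}
\item[\rm(A1)] every $x_i\ne w$ determines $x_0$, and
\item[\rm(A2)] whenever $x_i=x_{i'}$ with $0\le i<i'<L$, there is $t$ with $i<t<i'$ such that $x_t\ne w$ and $x_t$ does not determine $x_i$.
\end{enumerate}
\end{definition}

\begin{claim}\label{cl:lift}
If $B$ has an admissible closed walk of length $L$, where $3\le L\le2k$, then $G$ contains $C_L$.
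\end{claim}

\begin{proof}
We choose $f_0,\dots,f_L\in\F'$ in turn, and put $v_i=f_i(x_i)$. Let $f_0$ be arbitrary. If $x_i=w$, let $f_{i+1}=f_i$. Otherwise use Lemma~\ref{lem:hom} to choose $f_{i+1}$ so that $f_{i+1}(x_i)=v_i$, and $f_{i+1}(y)\notin\{v_0,\dots,v_i\}$ for every $y$ not determined by $x_i$. In both cases $v_iv_{i+1}$ is the image of an edge of $B$ under $f_{i+1}$. By (A1), all the maps agree at $x_0$, so $v_L=v_0$.

Suppose that $v_i=v_{i'}$ for some $i<i'<L$. Put $y=x_{i'}$, so that $f_{i'}(y)=v_i$. Consider $t=i'-1,i'-2,\dots,i$ in turn. Since $f_{t+1}(y)=v_i$ belongs to $\{v_0,\dots,v_t\}$, either $x_t=w$ or $x_t$ determines $y$. In both cases $f_t(y)=f_{t+1}(y)=v_i$. At the end we have $f_i(y)=f_i(x_i)$, so $y=x_i$ because $f_i$ is injective. This contradicts (A2). Hence $v_0,\dots,v_{L-1}$ are distinct and form a cycle.
\end{proof}

It remains to find an admissible closed walk of length $2k$. By (D1), condition (A2) holds for two occurrences of a node whenever the walk visits a lower level between them. In particular, it always holds for $w$.

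We fix some more notation. Consider the highest level below $j$ that consists of a single node. Let $u$ be this node, and let its level be $j-h$. Since $m\ge2$, we have $2\le h\le k$. Every level strictly between $u$ and $w$ has at least two nodes, so no single inner node meets all increasing paths from $u$ to $w$. By Menger's theorem, there are two increasing paths $Q_1$ and $Q_2$ from $u$ to $w$ with no common inner node. By (D2), every node above $u$ other than $w$ determines $u$.

\subsection{A closed walk of length $2k$}\label{sec:route}

Here we treat case (i). Thus $\sum_{a\in U}d_S(a)\ge k$, by \eqref{eq:weight}.

If $U=\{a\}$, then $m\ge k$. For distinct $s_1,\dots,s_k\in S$, the walk $a\,s_1\,w\,s_2\,w\dots w\,s_k\,a$ has length $2k$ and is admissible. So assume that $|U|\ge2$. Then $h\ge3$. Let $x$ and $y$ be the nodes of $Q_1$ and $Q_2$ in $U$.

For distinct $a,b\in U$, a \emph{link of size $i$} from $a$ to $b$ is a walk
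\[
a\,s_1\,w\,s_2\,w\dots w\,s_i\,b
\]
in which $s_1,\dots,s_i$ are distinct nodes of $S$. It has length $2i$. A link of size $1$ exists exactly when $a$ and $b$ have a common neighbor in $S$. Call the pair $ab$ \emph{flexible} if there are distinct $s,s'\in S$ with $s$ adjacent to $a$ and $s'$ adjacent to $b$. A flexible pair has links of all sizes $2,\dots,m$. If $ab$ is not flexible, then $a$ and $b$ have the same single neighbor in $S$, and the only size is $1$. So the possible sizes always form an interval $[\mu(ab),M(ab)]$, where $\mu(ab)\le2$, and $M(ab)$ is $m$ for flexible pairs and $1$ for the others. The pair $xy$ is flexible.

A \emph{route} is a sequence $R$ of nodes of $U$ in which consecutive terms are distinct. Let $\mu(R)$ and $M(R)$ be the sums of $\mu$ and $M$ over its consecutive pairs. We say that $R$ \emph{realizes} every integer $J$ with $\mu(R)\le J\le M(R)$. For such $J$, the consecutive terms of $R$ can be joined by links to form a walk of length $2J$. In this walk (A2) holds for the nodes of $S$, since two occurrences of such a node lie in different links and are separated by a node of $U$.

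\begin{claim}\label{cl:insert}
Let $ab$ be a flexible consecutive pair of a route $R$. Let $R'$ be obtained by inserting a node $c\in U\setminus\{a,b\}$ between $a$ and $b$. Then $R'$ also has a flexible consecutive pair, and
\[
\mu(R')\le M(R)+1,\qquad M(R')\ge M(R)+d_S(c).
\]
\end{claim}

\begin{proof}
If neither $ac$ nor $cb$ were flexible, then $a$, $c$ and $b$ would have the same single neighbor in $S$, and $ab$ would not be flexible. So at least one of them is flexible. If both are, then $M(ac)+M(cb)=2m\ge m+d_S(c)$. If only one is, then $d_S(c)=1$ and $M(ac)+M(cb)=m+1$. As $M(ab)=m$, this gives the second inequality.

For the first inequality it suffices to show that $\mu(ac)+\mu(cb)\le m+1$. This is clear if $m\ge3$. If $m=2$, then each node of $S$ is adjacent to $a$ or to $b$. So $c$ has a common neighbor in $S$ with one of them, and the sum is at most $3$.
\end{proof}

It follows that a sequence of such insertions leaves no gaps. If it starts with $R$ and ends with $R^*$, then every integer from $\mu(R)$ to $M(R^*)$ is realized by one of the routes in the sequence.

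Call a route from $x$ to $y$ \emph{good} if between any two occurrences of a node there is a term that does not determine this node. A good route stays good when we insert a node that does not yet occur in it. Put
\[
J=k-h+2,\qquad\text{so that}\qquad 2\le J\le k-1 .
\]
It is enough to find a good route that realizes $J$. Indeed, we can then follow $Q_1$ from $u$ to $x$, follow the links of the route to $y$, and return to $u$ along $Q_2$. This closed walk has length $2(h-2)+2J=2k$. It satisfies (A1) because it starts at $u$. It satisfies (A2) because the route is good and no node below $U$ is repeated.

Start with the route $(x,y)$, and insert the other nodes of $U$ one at a time as in Claim~\ref{cl:insert}. All these routes are good. Together they realize every integer from $2$ to
\[
m+\sum_{c\in U\setminus\{x,y\}}d_S(c)\ \ge\ m+k-d_S(x)-d_S(y).
\]
We are done if $J$ is in this range. Otherwise, since $2\le J\le k-1$, we have
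\[
J\ge3\qquad\text{and}\qquad d_S(x)+d_S(y)\ge m+2 .
\]
Then $x$ and $y$ have a common neighbor in $S$, so $\mu(xy)=1$. Moreover $d_S(x),d_S(y)\ge2$, so every pair containing $x$ or $y$ is flexible. We distinguish three cases.

\medskip
a) Suppose that every node of $U$ determines $x$. By (D2) and transitivity, so does every node of $S$. Start with the route $(x,y,x)$, and insert the other nodes of $U$ one at a time. These routes realize every integer from $2$ to $2m+\sum_{c\ne x,y}d_S(c)$, which is at least $k$. One of them therefore gives a closed walk of length $2k$ that starts at $x$ and repeats no node of $U$. This walk is admissible. The same argument applies if every node of $U$ determines $y$.

\medskip
b) Suppose that some $c\in U\setminus\{x,y\}$ does not determine $x$. The routes
\[
(x,y),\qquad(x,c,y),\qquad(x,c,x,y)
\]
are good, and each arises from the previous one by an insertion as in Claim~\ref{cl:insert}. The last one has $M=3m\ge d_S(x)+d_S(y)+d_S(c)$. After the remaining nodes of $U$ are inserted, we have $M\ge k$. So one of these good routes realizes $J$. If instead $c$ does not determine $y$, use $(x,y,c,y)$ in place of $(x,c,x,y)$.

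\medskip
c) If neither a) nor b) applies, then $y$ does not determine $x$ and $x$ does not determine $y$. Hence the route $(x,y,x,y)$ is good. It has $\mu=3\le J$ and $M=3m$. After the remaining nodes of $U$ are inserted, we have $M\ge k$. So again a good route realizes $J$.

\medskip
In every case $B$ has an admissible closed walk of length $2k$. By Claim~\ref{cl:lift}, $G$ contains $C_{2k}$, a contradiction. This proves Claim~\ref{cl:bundles}, and hence Proposition~\ref{prop}, in case (i). \qed

\section{Graphs without $C_4$}\label{sec:c4}

We now treat case (ii) of Proposition~\ref{prop}, with the notation of Sections~\ref{sec:discard} and~\ref{sec:lift}. Here $\sum_{a\in U}d_S(a)\ge3$. Also $B$ is $C_4$-free, since it embeds in $G$.

\begin{claim}\label{cl:sibling}
Two distinct parents of the same node of $B$ do not determine each other in either direction.
\end{claim}

\begin{proof}
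Suppose that $a$ and $b$ are distinct parents of $z$, and that $a$ determines $b$. Consider the closed walk $b\,z\,a\,z\,b$. It satisfies (A1), since either $z=w$ or $z$ determines $b$ by (D2). It satisfies (A2) by (D1). So $G$ contains $C_4$ by Claim~\ref{cl:lift}, a contradiction.
\end{proof}

a) Suppose that $m\ge3$. Let $s$ and $s'$ be the nodes of $Q_1$ and $Q_2$ in $S$, and put $t=k-h+1\ge1$. As $|S|\ge3$, there is a sequence $s=s_0,s_1,\dots,s_t=s'$ in $S$ in which consecutive terms are distinct. Follow $Q_1$ from $u$ to $s$, then the walk $s_0\,w\,s_1\,w\dots w\,s_t$, and return to $u$ along $Q_2$. This closed walk has length $2(h-1)+2t=2k$. Between two occurrences of a node of $S$ there is a different node of $S$. So the walk is admissible by Claim~\ref{cl:sibling}.

\medskip
b) Suppose that $S=\{s,s'\}$. One of these nodes, say $s$, has at least two parents, so $|U|\ge2$ and $h\ge3$. We may assume that $Q_1$ ends with $x\,s\,w$ and $Q_2$ ends with $y\,s'\,w$. Let $c\ne x$ be another parent of $s$. Since $B$ is $C_4$-free, $s$ and $s'$ have no common parent, and so $c\ne y$.

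Follow $Q_1$ from $u$ to $x$. Then take $2(k-h)$ steps along the walk $x\,s\,c\,s\,x\,s\,c\dots$, ending at $x$ or at $c$. Continue with $s\,w\,s'\,y$, and return to $u$ along $Q_2$. This closed walk has length
\[
2(h-2)+2(k-h)+4=2k .
\]
The only nodes that can repeat are $x$, $c$ and $s$. Two occurrences of $x$ are separated by $c$, and two occurrences of $c$ are separated by $x$. Two occurrences of $s$ are separated by a node of $U$. So the walk is admissible by Claim~\ref{cl:sibling} and (D1).

\medskip
In both cases $G$ contains $C_{2k}$ by Claim~\ref{cl:lift}, a contradiction. This completes the proof of Proposition~\ref{prop}. \qed

\section{Sharp Results}\label{sec:sharp}

Let $k$ be odd, and let $H$ be the incidence graph of a generalized $(k+1)$-gon of order $(s,t)$. We recall its parameters from \citet{VM}. The graph $H$ has girth $2k+2$. Its parts have sizes $(s+1)\sigma$ and $(t+1)\sigma$, and it has $(s+1)(t+1)\sigma$ edges, where
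\[
\sigma=1+st+\dots+(st)^{(k-1)/2}.
\]
Generalized hexagons of order $(q,q)$ exist for all prime powers $q$. Generalized octagons of order $(q,q^2)$ exist whenever $q$ is an odd power of $2$.

\begin{theorem}\label{thm:sharp}
As $n\to\infty$,
\[
z(n,4n,C_{10})=(4+o(1))\,n^{6/5}.
\]
As $q\to\infty$ through the odd powers of $2$,
\[
z(q^{10},6q^{11},C_{14})=(6+o(1))\,q^{12}.
\]
\end{theorem}

\begin{proof}
The upper bounds follow from Theorem~\ref{thm:bip}, since
\[
4^{2/5}(4n^2)^{3/5}=4n^{6/5}\qquad\text{and}\qquad 6^{3/7}(6q^{21})^{4/7}=6q^{12}.
\]

For the first lower bound, let $q$ be the largest prime with $1+q+\dots+q^5\le n$. Then $q=(1+o(1))n^{1/5}$. Let $H$ come from a generalized hexagon of order $(q,q)$. By Lemma~\ref{lem:blow}, $H^{(5)}$ is $C_{10}$-free. It has $(4+o(1))n^{6/5}$ edges, and its parts have sizes at most $n$ and $4n$.

For the second, let $H$ come from a generalized octagon of order $(q,q^2)$, with $Y$ its larger part. Then $H^{(7)}$ is $C_{14}$-free and has $(6+o(1))q^{12}$ edges. Its parts have sizes $(1+o(1))q^{10}$ and $(6+o(1))q^{11}$. All vertices in a part have the same degree, so deleting the surplus vertices removes only $o(q^{12})$ edges.
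\end{proof}

\begin{remark}
Let $k$ be odd, and let $g_k(a,b)$ be the largest number of edges in a bipartite graph of girth greater than $2k$ with parts of sizes $a$ and $b$. The Moore bound of \citet{Hoory} gives
\[
g_k(a,b)\le(ab)^{\frac{k+1}{2k}}+O_k(a+b).
\]
By Lemma~\ref{lem:blow}, we also have $(k-1)\,g_k(a,b)\le z(a,(k-1)b,C_{2k})$. Substituting Theorem~\ref{thm:bip} on the right returns exactly the main term of the Moore bound. So a smaller coefficient in Theorem~\ref{thm:bip} would improve the Moore bound by a constant factor.

Similarly, taking $a=(k-1)b$ shows that lowering the coefficient in Theorem~\ref{thm:main} by a factor greater than $2^{1/k}$ would improve the Moore bound for these part sizes. We do not claim that Theorem~\ref{thm:main} is attained for $k\ge3$. For general $k$, even the exponent $1+1/k$ is not known to be correct.
\end{remark}

We expect that the graphs $H^{(k)}$ are essentially the only way to reach the bound of Theorem~\ref{thm:bip}. For parts of equal size this would give the following equivalence, in which the ``if'' direction is Lemma~\ref{lem:blow}.

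\begin{conjecture}
Let $k\ge3$ be odd. Then $z(n,n,C_{2k})=(1+o(1))(k-1)^{\frac{k-1}{2k}}n^{1+1/k}$ if and only if
\[
g_k\bigl((k-1)b,\,b\bigr)=(1+o(1))\bigl((k-1)b^2\bigr)^{\frac{k+1}{2k}}\qquad\text{as }b\to\infty .
\]
\end{conjecture}

\begin{thebibliography}{99}

\bibitem[Alon and Shikhelman(2016)]{AS}
N.~Alon and C.~Shikhelman. Many $T$ copies in $H$-free graphs. \emph{J. Combin. Theory Ser. B}, 121:146--172, 2016.

\bibitem[Blakley and Roy(1965)]{BR}
G.~R. Blakley and P.~Roy. A H\"older type inequality for symmetric matrices with nonnegative entries. \emph{Proc. Amer. Math. Soc.}, 16:1244--1245, 1965.

\bibitem[Bondy and Simonovits(1974)]{BS}
J.~A. Bondy and M.~Simonovits. Cycles of even length in graphs. \emph{J. Combin. Theory Ser. B}, 16:97--105, 1974.

\bibitem[Bukh and Jiang(2017)]{BJ}
B.~Bukh and Z.~Jiang. A bound on the number of edges in graphs without an even cycle. \emph{Combin. Probab. Comput.}, 26:1--15, 2017.

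\bibitem[Erd\H{o}s and Gallai(1959)]{EG}
P.~Erd\H{o}s and T.~Gallai. On maximal paths and circuits of graphs. \emph{Acta Math. Acad. Sci. Hungar.}, 10:337--356, 1959.

\bibitem[Faudree and Simonovits(1983)]{FS}
R.~J. Faudree and M.~Simonovits. On a class of degenerate extremal graph problems. \emph{Combinatorica}, 3:83--93, 1983.

\bibitem[F\"uredi(1983)]{F}
Z.~F\"uredi. On finite set-systems whose every intersection is a kernel of a star. \emph{Discrete Math.}, 47:129--132, 1983.

\bibitem[F\"uredi et~al.(2006)]{FNV}
Z.~F\"uredi, A.~Naor and J.~Verstra\"ete. On the Tur\'an number for the hexagon. \emph{Adv. Math.}, 203:476--496, 2006.

\bibitem[Gerbner et~al.(2020)]{GGMV}
D.~Gerbner, E.~Gy\H{o}ri, A.~Methuku and M.~Vizer. Generalized Tur\'an problems for even cycles. \emph{J. Combin. Theory Ser. B}, 145:169--213, 2020.

\bibitem[Gerbner and Palmer(2026)]{GP}
D.~Gerbner and C.~Palmer. Survey of generalized Tur\'an problems---counting subgraphs. \emph{Electron. J. Combin.}, Dynamic Survey DS27, 2026.

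\bibitem[Gishboliner and Shapira(2020)]{GS}
L.~Gishboliner and A.~Shapira. A generalized Tur\'an problem and its applications. \emph{Int. Math. Res. Not.}, 2020(11):3417--3452, 2020.

\bibitem[Gy\H{o}ri et~al.(2019)]{GSTZ}
E.~Gy\H{o}ri, N.~Salia, C.~Tompkins and O.~Zamora. The maximum number of $P_\ell$ copies in $P_k$-free graphs. \emph{Discrete Math. Theor. Comput. Sci.}, 21(1):\#14, 2019.

\bibitem[Han and Chen(2026)]{HC}
Z.~Han and Y.~Chen. Counting shorter even cycles in graphs forbidding an even cycle. arXiv:2611.24238, 2026.

\bibitem[He(2021)]{He}
Z.~He. A new upper bound on the Tur\'an number of even cycles. \emph{Electron. J. Combin.}, 28(2):P2.41, 2021.

\bibitem[Hoory(2002)]{Hoory}
S.~Hoory. The size of bipartite graphs with a given girth. \emph{J. Combin. Theory Ser. B}, 86:215--220, 2002.

\bibitem[Lam and Verstra\"ete(2005)]{LV}
T.~Lam and J.~Verstra\"ete. A note on graphs without short even cycles. \emph{Electron. J. Combin.}, 12:N5, 2005.

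\bibitem[Lazebnik et~al.(1994)]{LUW}
F.~Lazebnik, V.~A. Ustimenko and A.~J. Woldar. Properties of certain families of $2k$-cycle-free graphs. \emph{J. Combin. Theory Ser. B}, 60:293--298, 1994.

\bibitem[Liu and Wu(2026)]{LW}
Z.~Liu and C.~Wu. Generalized Tur\'an problems for shorter even cycles. arXiv:2609.37376, 2026.

\bibitem[Naor and Verstra\"ete(2005)]{NV}
A.~Naor and J.~Verstra\"ete. A note on bipartite graphs without $2k$-cycles. \emph{Combin. Probab. Comput.}, 14:845--849, 2005.

\bibitem[Pikhurko(2012)]{P}
O.~Pikhurko. A note on the Tur\'an function of even cycles. \emph{Proc. Amer. Math. Soc.}, 140:3687--3692, 2012.

\bibitem[Van Maldeghem(1998)]{VM}
H.~Van Maldeghem. \emph{Generalized Polygons}. Birkh\"auser, Basel, 1998.

\bibitem[Verstra\"ete(2000)]{V}
J.~Verstra\"ete. On arithmetic progressions of cycle lengths in graphs. \emph{Combin. Probab. Comput.}, 9:369--373, 2000.

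\bibitem[Zhao and Wang(2026)]{ZW}
X.~Zhao and Y.~Wang. Counting even cycles and even paths with bounded circumference. arXiv:2607.04357, 2026.

\end{thebibliography}

\end{document}
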